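\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hcal}{\mathcal{H}}
\renewcommand{\phi}{\varphi}
\numberwithin{equation}{section}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{mainprop}{{\sc Proposition}}
\newtheorem{maincor}{{\sc Corollary}}
\newtheorem{maindefin}{{\sc Definition}}
\newtheorem{lem}{Lemma}

\title[The fourth moment of eigenfunctions]
{A Gaussian lower bound for the fourth moment of eigenfunctions on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a complete negatively curved surface of finite area, we show that real Laplace eigenfunctions of mean square one have fourth moment at least $3-o(1)$, the value predicted by Berry's random wave conjecture. The same bound holds for every limiting value distribution of variance one. In particular the sine wave of variance one is not a local weak limit of eigenfunctions, which solves a problem of Abert, Bergeron and Le Masson in dimension two. No eigenfunctions are discarded, and neither arithmetic structure nor quantum unique ergodicity is assumed. The main step is a restriction theorem for $\phi_j\otimes\phi_j$ on the diagonal of $M\times M$, which takes the form of Wick's formula.
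\end{abstract}

\maketitle

The subject of this article is the value distribution of eigenfunctions on a surface. Throughout, $(M,g)$ is a smooth, connected, complete surface of finite area without boundary, $K$ is its curvature, and $dx$ is the area measure normalized to have mass one. We write $|E|=\int_E dx$. We consider an arbitrary sequence of real eigenfunctions,
\begin{equation}\label{EIG}
\Delta\phi_j=\lambda_j^2\phi_j,\qquad \int_M\phi_j^2\,dx=1,\qquad \lambda_j\to\infty .
\end{equation}
When $K<0$, Berry's conjecture \cite{B,HR} predicts that the value distributions $\nu_j=(\phi_j)_*dx$ tend to the standard Gaussian. Its moment form (see \cite{Hum}) predicts that the averages of $\phi_j^n$ over fixed regions tend to the Gaussian moments. The case $n=2$ is quantum unique ergodicity on the base. The case $n=3$ was proved for Hecke--Maass forms by Watson \cite{W} and, with smooth weights, by Huang \cite{Hua}. Wang and Zhang \cite{WZ} recently proved it on surfaces whose curvature is almost everywhere nonzero. We are concerned with the next case,
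\begin{equation}\label{CONJ}
\int_M\phi_j^4\,dx\to3 .
\end{equation}

The earlier results on \eqref{CONJ} known to us are arithmetic. Buttcane and Khan \cite{BK} proved it for Hecke--Maass forms on the modular surface under the generalized Lindel\"of hypothesis. Humphries and Khan \cite{HK} proved it unconditionally for dihedral forms. Ki \cite{Ki} obtained the upper bound $O(\lambda_j^\epsilon)$ for Hecke--Maass forms on the modular surface. We prove the lower bound in \eqref{CONJ} for all eigenfunctions of every negatively curved surface.

A more precise form of Berry's conjecture is due to Ingremeau \cite{I} and to Abert, Bergeron and Le Masson \cite{ABL}. Choose a point $x\in M$ and an orthonormal frame at $x$ at random, and form the random function $y\mapsto\phi_j(\exp_x(y/\lambda_j))$ on $\R^2$. A subsequential limit in law, for locally uniform convergence, is called a {\it local weak limit}. Conjecturally the only one is the Gaussian monochromatic wave. As a first step, \cite{ABL} poses the problem of excluding, in negative curvature, the invariant sine wave. Normalized to match \eqref{EIG}, this is
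\begin{equation}\label{SINE}
y\mapsto\sqrt2\cos(\omega\cdot y+\vartheta),
\end{equation}
where the unit vector $\omega$ and the phase $\vartheta$ are independent and uniform. It has the same covariance as the Gaussian wave, and its odd moments vanish. So it cannot be detected by moments of order at most three.

\begin{maindefin}\label{FULL}
A limit law is a weak limit $\nu$ of a subsequence of $(\nu_j)$. It has full variance if $\int t^2\,d\nu(t)=1$.
\end{maindefin}

By Fatou's lemma one always has $\int t^2d\nu\le1$. Equality means that no $L^2$ mass concentrates on sets of vanishing area. Our results hold under the hypothesis
\begin{equation}\label{CURV}
K<0\ \text{ everywhere},\qquad\text{or}\qquad M\text{ is closed and }K>0\ \text{ everywhere}.
\end{equation}

\begin{maintheo}\label{LAW}
Assume \eqref{CURV}. Then every limit law $\nu$ of full variance satisfies
$$\int t^4\,d\nu(t)\ \ge\ 3 .$$
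\end{maintheo}

\begin{maincor}\label{NOSINE}
Assume \eqref{CURV}. Then the sine wave \eqref{SINE} is not a local weak limit. Neither is any stationary random field which is almost surely a finite sum of plane waves of frequency one, with spatial mean square one.
\end{maincor}

For the moments of the eigenfunctions themselves, no hypothesis on the variance is needed.

\begin{maintheo}\label{MOMENT}
Assume \eqref{CURV}. Then every sequence \eqref{EIG} satisfies
$$\liminf_{j\to\infty}\int_M\phi_j^4\,dx\ \ge\ 3 .$$
If \eqref{CONJ} holds, then for every measurable $E\subset M$,
\begin{equation}\label{LOCAL}
\int_E\phi_j^2\,dx\to|E|,\qquad \int_E\phi_j^4\,dx\to3|E| .
\end{equation}
\end{maintheo}

Thus the single upper bound $\limsup\int\phi_j^4\le3$ implies the cases $n=2$ and $n=4$ of the moment conjecture on all sets.

\subsection{Examples}
Some condition on the metric is necessary, since the eigenfunctions $\sqrt2\cos(k\cdot x)$ of a flat torus have fourth moment $3/2$. The round sphere shows that the constant $3$ cannot be raised under \eqref{CURV}.

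\begin{maincor}\label{SPHERE}
The minimum of $\int_{S^2}\phi^4dx$ over real spherical harmonics of degree $\ell$ with $\int\phi^2dx=1$ tends to $3$ as $\ell\to\infty$.
\end{maincor}

In the arithmetic case we remove the Lindel\"of hypothesis from the lower bound of \cite{BK}, and we localize the asymptotics of \cite{BK,HK}.

\begin{maincor}\label{ARITH}
Real Maass cusp forms of any cofinite Fuchsian group, normalized by \eqref{EIG}, satisfy $\liminf\int\phi_j^4dx\ge3$. The limits \eqref{LOCAL} hold for the dihedral Maass newforms of a fixed squarefree discriminant $D\equiv1\pmod 4$, $D>1$. Under the generalized Lindel\"of hypothesis they hold for the Hecke--Maass cusp forms of $SL(2,\Z)$.
\end{maincor}

\subsection{Outline of the proof of Theorem \ref{LAW}}
We need some notation; the semiclassical background is in \S\ref{APP}. Let $\pi:T^*M\to M$ be the projection and $G^t$ the geodesic flow on $S^*M$. For $a\in C_c^\infty(T^*M)$, let $\Op(a)$ be its quantization with $h=\lambda_j^{-1}$, and put $\check a(x,\xi)=a(x,-\xi)$. After passing to a subsequence, $(\phi_j)$ has a semiclassical measure $\mu$, which is a $G^t$-invariant measure on $S^*M$. When $\pi_*\mu=\rho\,dx$ we disintegrate $\mu=\int\mu_x\,dx$, where $\mu_x$ is a measure of mass $\rho(x)$ on $S_x^*M$, and we set
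$$\rho[a](x)=\int_{S^*_xM}a\,d\mu_x .$$

The norms $\|\phi_j\|_{L^4}$ may diverge even if $\nu$ has a finite fourth moment. We therefore work with approximations as well.

\begin{maindefin}\label{ADM}
A sequence of real functions $f_j$ is admissible if $\|f_j-\phi_j\|_{L^2}\to0$ and the $f_j^4$ are uniformly integrable. Two symbols $a_1,a_2$ are transversal if there is no $(x,\xi)\in S^*M\cap\supp a_1$ such that $(x,\xi)$ or $(x,-\xi)$ lies in $\supp a_2$.
\end{maindefin}

The restriction theorem holds on every surface, with no curvature assumption.

\begin{maintheo}\label{WICK}
Suppose that $(\phi_j)$ has semiclassical measure $\mu$, and that $\pi_*\mu=\rho\,dx$ with $\rho\in L^2$. Let $f_j=\phi_j$, or let $(f_j)$ be admissible. If $w\in C_c^\infty(M)$, $a_1,\dots,a_4\in C_c^\infty(T^*M)$, and $a_1,a_2$ are transversal, then
\begin{equation}\label{WICKF}
\lim_{j\to\infty}\int_M w\prod_{k=1}^4\Op(a_k)f_j\;dx
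=\int_M w\,(\rho_{13}\rho_{24}+\rho_{14}\rho_{23})\,dx,
\qquad \rho_{kl}=\rho[a_k\check a_l].
\end{equation}
\end{maintheo}

Since $\rho_{12}=0$, this is Wick's formula for Gaussian variables with covariances $\rho_{kl}$. It gives no information about parallel waves. To see that transversal pairs exhaust $\mu_x\times\mu_x$, we use the curvature.

\begin{mainprop}\label{NOATOM}
Assume \eqref{CURV}. Let $\mu$ be any finite $G^t$-invariant measure on $S^*M$ such that $\pi_*\mu=\rho\,dx$ with $\rho\in L^2$. Then $\mu_x$ has no atoms for almost every $x$.
\end{mainprop}

We then split $f_j^2$ into the products of waves in distinct directions and a remainder. By Theorem \ref{WICK} and Proposition \ref{NOATOM}, the first part contributes $2\rho^2$ to $f_j^4$. The remainder converges weakly to $\rho$, so it contributes at least $\rho^2$. This gives the following estimate, from which Theorems \ref{LAW} and \ref{MOMENT} follow by truncating $\phi_j$.

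\begin{mainprop}\label{LOWER}
Assume \eqref{CURV}. Suppose that $(\phi_j)$ has semiclassical measure $\mu$ and that $(f_j)$ is admissible. Then $\pi_*\mu=\rho\,dx$ with $\rho\in L^2$ and $\int\rho\,dx=1$. Moreover, for $0\le w\in C_c^\infty(M)$,
$$\liminf_{j\to\infty}\int_M wf_j^4\,dx\ \ge\ 3\int_M w\rho^2\,dx .$$
\end{mainprop}

\subsection{Comparison with restriction to a hypersurface}
The idea behind Theorem \ref{WICK} is that of Toth and Zelditch \cite{TZ}. If $\gamma_H$ is restriction to a hypersurface $H$, they average $\gamma_H^*\gamma_H$ over the wave group. Two unit covectors with the same restriction to $H$ are equal or are mirror images. The average therefore splits into a pseudo-differential operator and a Fourier integral operator attached to the reflection. For asymmetric $H$ they show that the second part is negligible along a subsequence of density one.

We view $\int\phi_j^4$ as the squared norm of the restriction of $\phi_j\otimes\phi_j$ to the diagonal of $M\times M$. The diagonal has codimension two, but there are two commuting wave groups to average over. The reflection is now $(\xi_1,\xi_2)\mapsto(\xi_2,\xi_1)$. It comes from the exchange of the factors, which fixes $\phi_j\otimes\phi_j$. So we are in the fully symmetric case, where the reflected term is as large as the pseudo-differential one. These are the two terms of \eqref{WICKF}. Since neither has to be removed by averaging over the spectrum, the formula holds for the whole sequence. In the proof we carry out the time average one factor at a time (Lemma \ref{CONE}), which avoids composing Fourier integral operators.

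Several other ideas are borrowed. Lemma \ref{FOUR} underlies Zygmund's $L^4$ bound on the torus \cite{Zy}. The convergence of products with disjoint singular directions is the principle behind \cite[Theorem 8.2.10]{Ho} and compensated compactness \cite{G,T}. Uniform integrability is used to absorb $L^1$ errors in the div-curl lemma in \cite{CDM}. Projections of invariant measures were studied by energy integrals in \cite{LL}, and by rectifiability in \cite{HJJL}.

\subsection{Further questions}
We do not prove the upper bound in \eqref{CONJ}. We also do not show that limit laws have full variance. In particular, zero and small multiples of \eqref{SINE} are not excluded as local weak limits. Lemma \ref{FOUR} fails in dimension three and higher, and we do not address the sine wave problem there.

\subsection{Organization}
The geometric preliminaries are in \S\ref{GEOM}, and Proposition \ref{NOATOM} is proved in \S\ref{ATOMS}. The time average is analysed in \S\ref{AVERAGE} and applied to the diagonal in \S\ref{DIAG}. Theorems \ref{LAW} and \ref{MOMENT} are proved in \S\ref{PROOF}, and the corollaries in \S\ref{EX}.

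\section{Geometry of pairs of geodesics}\label{GEOM}

\subsection{The two branches over the diagonal}
A covector $(\xi_1,\xi_2)$ at $(x,x)$ restricts to $\xi_1+\xi_2$ on the diagonal. For unit covectors with nonzero sum, the sum determines the pair up to order. We use this fact in the following form.

\begin{lem}\label{FOUR}
Four unit vectors in a Euclidean plane with sum zero form two antipodal pairs.
\end{lem}

\begin{proof}
This is clear if $\sigma=\xi_1+\xi_2$ vanishes. Otherwise the unit circles centred at $0$ and at $\sigma$ meet exactly in $\{\xi_1,\xi_2\}$. The point $-\xi_3$ lies on both, because $|\sigma+\xi_3|=|\xi_4|=1$.
\end{proof}

\subsection{Flow boxes}
We identify vectors with covectors. Given a point of $S^*M$, choose coordinates $(t,y)$ centred at its base point so that it points along $\partial_t$. Nearby geodesics are graphs $y=Y(t,z)$, $|t|\le t_0$. Here $z=(Y(0),Y'(0))$ ranges over a small open disc $\Sigma\subset\R^2$, and $Y$ solves a smooth second order equation in $t$. The pairs $(t,z)$ parametrize a {\it flow box} in $S^*M$.

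For $z'=z+(q,p)\in\Sigma$ put $D(t)=Y(t,z')-Y(t,z)$. Then $D(0)=q$, $D'(0)=p$ and $|D''|\le C(|D|+|D'|)$. We fix $t_0\le1$ so small that
\begin{equation}\label{DPRIME}
|D'(t)-p|\le\tfrac1{10}(|q|+|p|),\qquad |t|\le t_0 .
\end{equation}
Set $c=t_0/4$ and define the open cone
$$X=\{(q,p):|q|<c|p|\}.$$
We call the part $|t|<c/4$ of the box its {\it core}. Countably many cores cover $S^*M$.

\begin{lem}\label{CROSS}
{\rm (i)} If $z'-z\in X$, then $D$ has a zero in $|t|<t_0/2$, and $\frac12|z-z'|\le|D'(t)|\le2|z-z'|$ for $|t|\le t_0$.

{\rm (ii)} If $z'-z\notin X$, then $|D(t)|\ge\frac c4|z-z'|$ for $|t|\le c/4$.

{\rm (iii)} Let $e\ne0$ be a tangent vector to $\Sigma$ at $z$. If the normal Jacobi field determined by $e$ vanishes in the core, then $e\in X$.
\end{lem}

\begin{proof}
In case (i), \eqref{DPRIME} gives $|D'-p|\le|p|/8$. The claims follow, since $|D(0)|<t_0|p|/4$. In case (ii), $|p|\le|q|/c$ and $|D'|\le 1.2\,|q|/c$. Hence $|D(t)|\ge|q|/2\ge\frac c4|z-z'|$ for $|t|\le c/4$. For (iii), suppose $e\notin X$, apply (ii) to $z'=z+se$, and let $s\to0$. This gives $\partial_zY(t,z)\cdot e\neq0$ in the core. Since $\partial_y$ is transverse to the geodesic, the normal Jacobi field does not vanish there.
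\end{proof}

\section{Invariant measures: Proof of Proposition \ref{NOATOM}}\label{ATOMS}

By invariance, $\mu=ds\,dm(z)$ in a flow box, where $s$ is arc length and $m$ is a finite measure on $\Sigma$. The holonomy maps of the flow between transversals are local diffeomorphisms which preserve these measures. The measure $dt\,dm$ is comparable to $\mu$ on the box, so its image under $(t,z)\mapsto(t,Y(t,z))$ has a density $\tilde\rho\in L^2(dt\,dy)$. In particular,
\begin{equation}\label{SLICE}
Y(t,\cdot)_*m=\tilde\rho(t,y)\,dy\qquad\text{for almost every }t .
\end{equation}

\subsection{The crossing energy}

\begin{lem}\label{ENERGY}
For $m$-almost every $z$,
\begin{equation}\label{EN}
\int_{z+X}\frac{dm(z')}{|z-z'|}<\infty,\qquad\text{and hence}\qquad m\big((z+X)\cap B(z,r)\big)=o(r).
\end{equation}
\end{lem}

\begin{proof}
Let $\tau_\delta(z,z')$ be the length of $\{|t|\le t_0:|D(t)|\le\delta\}$. By \eqref{SLICE},
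$$\frac1\delta\iint\tau_\delta\,dm\,dm
=\frac1\delta\iiint_{|y-y'|\le\delta}\tilde\rho(t,y)\tilde\rho(t,y')\,dy\,dy'dt\le2\|\tilde\rho\|_{L^2}^2 .$$
If $z'-z\in X$, then $\tau_\delta\ge\delta/|z-z'|$ for small $\delta$, by Lemma \ref{CROSS}(i). By Fatou's lemma the integral in \eqref{EN} is an $m$-integrable function of $z$.
\end{proof}

\subsection{The transverse measure has no one-dimensional part}
Write $\hcal^1$ for Hausdorff measure and put $\Theta(z)=\limsup_{r\to0}m(B(z,r))/r$. We use two classical facts about the plane.

\begin{itemize}
\item If $\Theta\le L$ on a Borel set $Z$, then $m(Z)\le CL\,\hcal^1(Z)$. If $\Theta\ge L$ on $Z$, then $m(Z)\ge C^{-1}L\,\hcal^1(Z)$. Here $C$ is absolute \cite[Theorem 6.9]{Ma}.
\item Let $\hcal^1(Z)<\infty$, and suppose that $Z$ meets every $C^1$ curve in a set of length zero. Then $\limsup_{r\to0}r^{-1}\hcal^1(Z\cap(z+X)\cap B(z,r))>0$ for $\hcal^1$-almost every $z\in Z$ \cite[Corollary 15.16]{Ma}.
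\end{itemize}

\begin{lem}\label{DENSITY}
Under \eqref{CURV}, $\Theta=0$ holds $m$-almost everywhere, in every flow box.
\end{lem}

\begin{proof}
The set $\{\Theta=\infty\}$ is $\hcal^1$-null. Its image under each Lipschitz map $Y(t,\cdot)$ is therefore Lebesgue null, so the set is $m$-null by \eqref{SLICE}.

Suppose that $Z=\{L^{-1}\le\Theta\le L\}$ has positive $m$-measure for some $L$. On $Z$ the measures $m$ and $\hcal^1$ are comparable. By \eqref{EN} and the second fact, $Z$ meets a $C^1$ curve in a set $Z'$ of positive measure.

Call a point $z$ {\it linear} if the measures $A\mapsto r^{-1}m(z+rA)$ converge vaguely, as $r\to0$, to the image of Lebesgue measure under $s\mapsto s\,e(z)$, for some vector $e(z)\ne0$. This vector is unique up to sign. Almost every $z\in Z'$ is linear. Indeed, $m(B(z,r)\setminus Z')=o(r)$ by the density theorem for $m$ and the bound $\Theta\le L$, while Lebesgue's differentiation theorem on the curve applies to $m|_{Z'}$. We remove the other points from $Z'$.

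A holonomy map $P$ is a local diffeomorphism preserving the transverse measures. So it takes linear points to linear points, and
$$e(Pz)=\pm\,dP_z\,e(z).$$
Thus, along the geodesic through $z\in Z'$, the vectors $e$ at all crossings of transversals determine the same nonzero normal Jacobi field $J$, up to sign. It satisfies $J''+KJ=0$.

Let $K<0$. Choose a compact set $Z''\subset Z'$ of positive measure on which $|e|$ is bounded. By Poincar\'e recurrence for the finite measure $\mu$, some orbit returns to $Z''$ at arbitrarily large positive and negative times. At these times $J^2$ is bounded. This is impossible, because $(J^2)''=2J'^2-2KJ^2>0$ on all of $\R$.

Let $M$ be closed and $K>0$. Fix countably many boxes whose cores cover $S^*M$. By Sturm's comparison theorem, $J$ vanishes somewhere, hence in one of these cores. Let $z'$ be the corresponding point of the transversal of that box. Then $z'$ is linear, and $e(z')\in X$ by Lemma \ref{CROSS}(iii). Since $X$ is open, \eqref{EN} fails at $z'$. Thus every orbit through $Z'$ meets one of countably many transversal null sets. The union of such orbits is $\mu$-null, contradicting $m(Z')>0$.
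\end{proof}

\subsection{Completion of the proof}
Fix a flow box, let $\delta$ tend to zero along a sequence, and put
$$H_{\delta,\alpha}(t,z)=\frac1{2\delta}\,m\{z'\in B(z,\alpha):|Y(t,z')-Y(t,z)|\le\delta\},\qquad
H=\lim_{\alpha\to0}\liminf_{\delta\to0}H_{\delta,\alpha}.$$
We split the points $z'$ according to the first two cases of Lemma \ref{CROSS}. This gives
$$\int_{|t|<c/4}H_{\delta,\alpha}(t,z)\,dt\le
C\,\frac{m(B(z,4\delta/c))}{\delta}+C\int_{(z+X)\cap B(z,\alpha)}\frac{dm(z')}{|z-z'|}.$$
For $m$-almost every $z$, the first term tends to zero with $\delta$ by Lemma \ref{DENSITY}, and the second tends to zero with $\alpha$ by Lemma \ref{ENERGY}. By Fatou's lemma, $H=0$ almost everywhere on the core.

Disintegrate $dt\,dm=\int m_{t,y}\,dt\,dy$, where $m_{t,y}$ is carried by $\{z:Y(t,z)=y\}$. Let $V$ run over a countable base of open subsets of $\Sigma$. By differentiation in $y$, for almost every $(t,y)$ and all $V$,
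$$\frac1{2\delta}\,m\{z'\in V:|Y(t,z')-y|\le\delta\}\to m_{t,y}(V).$$
By \eqref{SLICE}, this holds at $y=Y(t,z)$ for $dt\,dm$-almost every $(t,z)$. Taking $z\in V\subset B(z,\alpha)$, we obtain
$$m_{t,Y(t,z)}(\{z\})\le H(t,z)=0$$
almost everywhere on the core. The integral of the left side against $dt\,dm$ is
$$\iint_{|t|<c/4}\ \sum_z m_{t,y}(\{z\})^2\,dt\,dy .$$
So almost every $m_{t,y}$ with $|t|<c/4$ has no atoms. On the core, $\mu_x$ is equivalent to $m_{t,y}$ at $x=(t,y)$. Since countably many cores cover $S^*M$, Proposition \ref{NOATOM} follows. \qed

\section{Analysis of the time average}\label{AVERAGE}

In this section we omit the index $j$. Fix $x_0\in M$ and use normal coordinates at $x_0$, including for Fourier transforms. The notation $O(\lambda^{-\infty})$ applies to all derivatives.

\subsection{Recovering $\phi$ from its restriction to a circle}
Let $r_0$ be small compared with the injectivity radius near $x_0$, and put $\omega_\theta=(\cos\theta,\sin\theta)$.

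\begin{lem}\label{REP}
There is a radius $r\in[r_0,2r_0]$, depending on $\phi$, such that on $B(x_0,r_0/2)$
\begin{equation}\label{REPF}
\phi(x)=\lambda^{1/2}\int_{-\pi}^{\pi}e^{i\lambda S(x,\theta)}\,b(x,\theta)\cdot v(\theta)\,d\theta+O(\lambda^{-\infty}),
\end{equation}
where $S(x,\theta)=d(x,\exp_{x_0}(-r\omega_\theta))$. The functions $b$ and $v$ take values in ${\mathbb C}^2$. Uniformly in $\phi$, $b$ is bounded in $C^\infty$ and $v$ is bounded in $L^2$.
\end{lem}

\begin{proof}
Take a smooth function $\kappa$ equal to $1$ on $[0,4r_0]$ and to $0$ on $[5r_0,\infty)$, and form the time average
$$E_\lambda=\int_0^\infty\kappa(t)e^{i\lambda t}\,\frac{\sin t\sqrt\Delta}{\sqrt\Delta}\,dt .$$
Two integrations by parts give
$$(\Delta-\lambda^2)E_\lambda=I-\int_0^\infty(\kappa''+2i\lambda\kappa')e^{i\lambda t}\,\frac{\sin t\sqrt\Delta}{\sqrt\Delta}\,dt .$$
Write $d=d(x,y)$. By Hadamard's parametrix \cite[\S17.4]{Ho}, for small $t>0$ the kernel of $\sin(t\sqrt\Delta)/\sqrt\Delta$ vanishes for $t<d$ and equals $(t^2-d^2)_+^{-1/2}U(t,x,y)$, with $U$ smooth, up to a smooth function. By finite propagation speed this is a local statement. So the last integral has kernel $O(\lambda^{-\infty})$ for $d\le3r_0$. For $r_0/2\le d\le3r_0$, the substitution $t=d+s$ gives
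$$E_\lambda(x,y)=e^{i\lambda d}\int_0^\infty e^{i\lambda s}s^{-1/2}V(s,x,y)\,ds+O(\lambda^{-\infty})
=\lambda^{-1/2}e^{i\lambda d}\,b_0(x,y).$$
Here $V$ is smooth and vanishes for large $s$, and $b_0$ is bounded in $C^\infty$ uniformly in $\lambda$.

Since $\int(\phi^2+\lambda^{-2}|\nabla\phi|^2)\,dx=2$, we can choose $r\in[r_0,2r_0]$ so that the Cauchy data $v=(\phi,\lambda^{-1}\partial_r\phi)$ are bounded in $L^2(\partial B(x_0,r))$. Green's formula gives
$$\phi(x)=\int_{\partial B(x_0,r)}\big(E_\lambda(x,\cdot)\,\partial_r\phi-\phi\,\partial_rE_\lambda(x,\cdot)\big)+O(\lambda^{-\infty}),$$
which has the form \eqref{REPF}.
\end{proof}

\subsection{Products of two nearly parallel waves}
The next lemma says that the energy density of a narrow beam is smooth in every direction except across the beam. The estimate holds at all frequencies $\zeta$, with constants independent of $\lambda$.

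\begin{lem}\label{CONE}
Let $\xi_0\in S^*_{x_0}M$ and $0<\epsilon<1$. There is a neighbourhood $W$ of $(x_0,\xi_0)$ in $T^*M$ with the following property. If $a,a'\in C_c^\infty(W)$ and $w$ is smooth, then
$$F=w\,\Op(a)\phi\;\overline{\Op(a')\phi}$$
satisfies, for every $N$ and uniformly in $\phi$,
$$|\widehat F(\zeta)|\le C_N(1+|\zeta|)^{-N}\qquad\text{whenever}\quad|\zeta\cdot\xi_0|\ge\epsilon|\zeta| .$$
\end{lem}

\begin{proof}
Rotate the coordinates so that $\xi_0=(1,0)$, and put $n=(0,1)$. We have $\nabla_xS(x_0,\theta)=\omega_\theta$. So there are a neighbourhood $U$ of $x_0$ and a number $\theta_0>0$, independent of $r$, such that
\begin{equation}\label{MIXED}
|\partial_\theta\nabla_xS(x,\theta)-n|\le\epsilon/4,\qquad x\in U,\quad|\theta|\le\theta_0 .
\end{equation}
Choose $W$ with $\pi(W)\subset U\cap B(x_0,r_0/4)$, and so small that $(x,d_xS(x,\theta))$ stays a positive distance from $W$ when $\theta_0\le|\theta|\le\pi$.

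Apply $\Op(a)$ and $\Op(a')$ to \eqref{REPF}. By (A4) of \S\ref{APP}, the results again have the form \eqref{REPF}, with the same $S$ and $v$, with amplitudes supported in $x\in U$, and with the integral restricted to $|\theta|\le\theta_0$. The remainders change $F$ by $O(\lambda^{-\infty})$ on a fixed compact set, and may be dropped. It follows that
$$|\widehat F(\zeta)|\le\lambda\iint_{|\theta|,|\theta'|\le\theta_0}|I(\theta,\theta',\zeta)|\,|v(\theta)|\,|v(\theta')|\,d\theta\,d\theta',$$
where
$$I(\theta,\theta',\zeta)=\int e^{i(s\Psi(x)-x\cdot\zeta)}\,b_1(x,\theta,\theta')\,dx_1dx_2,\qquad s=\lambda(\theta-\theta').$$
Here $b_1$ is matrix valued and bounded in $C_c^\infty(U)$, and $\Psi(x)$ is the mean of $\partial_\theta S(x,\cdot)$ between $\theta'$ and $\theta$.

If $|\zeta\cdot\xi_0|\ge\epsilon|\zeta|$, the sine of the angle between $\zeta$ and the line $\R n$ is at least $\epsilon$. Hence $|sn-\zeta|\ge\epsilon\max(|s|,|\zeta|)$, and \eqref{MIXED} gives
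$$|s\nabla\Psi-\zeta|\ge\tfrac34\,\epsilon\max(|s|,|\zeta|).$$
The higher $x$-derivatives of the phase are $O(|s|)$. Integration by parts gives
$$|I|\le C_N(1+\lambda|\theta-\theta'|)^{-2}(1+|\zeta|)^{-N}.$$
By Schur's test, $|\widehat F(\zeta)|\le C_N(1+|\zeta|)^{-N}\|v\|_{L^2}^2$.
\end{proof}

\section{Restriction to the diagonal: Proof of Theorem \ref{WICK}}\label{DIAG}

We begin with a remark on admissible sequences. The $|f_j|^4$ are uniformly integrable if and only if, for each $\eta>0$, $(f_j)$ is the sum of a sequence bounded in $L^\infty$ and a sequence of $L^4$ norm at most $\eta$. By (A1), this property passes to $\Op(a)f_j$. A sequence with this property which tends to zero in $L^2$ also tends to zero in $L^4$.

\subsection{Reduction to the two branches}
Both sides of \eqref{WICKF} are linear in each symbol. Both vanish if the sets $\pi(\supp a_k)$ have no common point. Both also vanish if one of the supports misses $S^*M$, by (A2) and the preceding remark. By compactness and a partition of unity, it remains to prove the following local statement. Given $\xi_1,\dots,\xi_4\in S^*_{x_0}M$ with $\xi_1\ne\pm\xi_2$, formula \eqref{WICKF} holds when each $a_k$ is supported sufficiently near $(x_0,\xi_k)$.

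If $\sum\xi_k\ne0$, the left side is zero by (A5). The right side is zero as well, since for small supports $\rho_{kl}=0$ unless $\xi_k+\xi_l=0$.

If $\sum\xi_k=0$, Lemma \ref{FOUR} leaves two possibilities, which differ by the exchange of $a_3$ and $a_4$. We may assume that
$$\xi_3=-\xi_1,\qquad\xi_4=-\xi_2 .$$
Then $\rho_{14}=\rho_{23}=0$ for small supports. We work in normal coordinates at $x_0$ and absorb the density of $dx$ into $w$, so that integrals in the rest of this section are with respect to Lebesgue measure. Put
$$F_j=w\,\Op(a_1)\phi_j\,\Op(a_3)\phi_j,\qquad G_j=\Op(a_2)\phi_j\,\Op(a_4)\phi_j .$$
These functions have fixed compact support and are bounded in $L^1$. By (A1) and (A3) they converge as distributions to $F=w\rho_{13}$ and $G=\rho_{24}$, which lie in $L^2$. So their Fourier transforms converge pointwise and are uniformly bounded.

Choose $\epsilon$ so small that the closed cones $\Gamma_k=\{|\zeta\cdot\xi_k|\le\epsilon|\zeta|\}$, $k=1,2$, meet only at the origin. Since $\phi_j$ is real, $\Op(a_3)\phi_j$ is the complex conjugate of $\Op(\overline{\check a_3})\phi_j$, and $\check a_3$ is supported near $(x_0,\xi_1)$. The same applies to $a_4$ and $\xi_2$. For small supports, Lemma \ref{CONE} therefore gives
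\begin{equation}\label{DECAY}
|\widehat F_j(\zeta)|\le C(1+|\zeta|)^{-3}\ \text{ off }\Gamma_1,\qquad
|\widehat G_j(\zeta)|\le C(1+|\zeta|)^{-3}\ \text{ off }\Gamma_2 .
\end{equation}

\subsection{The case $f_j=\phi_j$}
At each $\zeta\ne0$, at least one of the bounds \eqref{DECAY} applies. By Parseval's formula and dominated convergence,
$$\int F_jG_j=\frac1{(2\pi)^2}\int\widehat F_j(\zeta)\widehat G_j(-\zeta)\,d\zeta\ \longrightarrow\ \int FG .$$
This is \eqref{WICKF}.

\subsection{Admissible sequences}
Define $F_j',G_j'$ in the same way with $f_j$ in place of $\phi_j$. Then $F_j'-F_j$ and $G_j'-G_j$ tend to zero in $L^1$, and $|F_j'|^2$ and $|G_j'|^2$ are uniformly integrable. In particular $F_j'\to F$ and $G_j'\to G$ weakly in $L^2$.

Let $Q$ be a Fourier multiplier whose symbol is real, even, homogeneous of degree zero, smooth away from the origin, equal to $0$ on $\Gamma_1$ and equal to $1$ on $\Gamma_2$. By \eqref{DECAY} and dominated convergence, $QF_j\to QF$ in $L^2$. By the Calder\'on--Zygmund theorem, $Q$ maps $L^1$ to weak $L^1$. Hence
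$$R_j=QF_j'-QF$$
tends to zero in measure. It is also bounded in $L^2$. For $\eta>0$,
$$\int|R_jG_j'|\le\eta\|G_j'\|_{L^1}+\|R_j\|_{L^2}\Big(\int_{|R_j|>\eta}|G_j'|^2\Big)^{1/2},$$
and the last integral tends to zero by uniform integrability. Thus $\int R_jG_j'\to0$, and so
$$\int(QF_j')\,G_j'\to\int(QF)\,G .$$
The same argument, with $I-Q$ applied to $G_j'$, gives
$$\int F_j'\,(I-Q)G_j'\to\int F\,(I-Q)G .$$
Since $Q$ is its own transpose, the sum of these two limits is $\int F_j'G_j'\to\int FG$. This completes the proof of Theorem \ref{WICK}. \qed

\section{Proof of Theorems \ref{LAW} and \ref{MOMENT}}\label{PROOF}

\subsection{Proof of Proposition \ref{LOWER}}
The sequence $f_j^2$ is bounded in $L^2$, and $f_j^2-\phi_j^2\to0$ in $L^1$. By (A3), $f_j^2$ converges weakly in $L^2$ to a density $\rho$ of $\pi_*\mu$. Testing against the constant function gives $\int\rho\,dx=1$.

By a partition of unity we may assume that $w$ is supported in an open set $U$ which carries an orthonormal frame. The frame assigns an unoriented direction $\theta\in\R/\pi\Z$ to each nonzero covector over $U$. Choose a real symbol $\beta\in C_c^\infty(T^*U\setminus0)$ with $\check\beta=\beta$, equal to $1$ near the unit covectors over $\supp w$. Let $\chi_1,\dots,\chi_n$ be smooth functions of $\theta$ with values in $[0,1]$ and disjoint supports. Put
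$$u_k=\Op(\beta\chi_k)f_j,\qquad T_j=\sum_{k\ne l}u_ku_l,\qquad \rho_k=\rho[\chi_k],$$
where the sum is over ordered pairs. The functions $u_k$ are real by (A1).

For $k\ne l$ the symbols $\beta\chi_k$ and $\beta\chi_l$ are transversal. By (A2) and the remark opening \S\ref{DIAG}, $f_j-\Op(\beta)f_j\to0$ in $L^4(\supp w)$. Theorem \ref{WICK} therefore gives
\begin{align*}
\int wf_j^2\,T_j\,dx&\to2\sum_{k\ne l}\int w\rho_k\rho_l\,dx,\\
\int wT_j^2\,dx&\to2\sum_{k\ne l}\int w\,\rho[\chi_k^2]\,\rho[\chi_l^2]\,dx\ \le\ 2\sum_{k\ne l}\int w\rho_k\rho_l\,dx .
\end{align*}
The sequence $T_j$ is bounded in $L^2$, and it tends weakly to zero by (A3), since $\chi_k\chi_l=0$. Hence $f_j^2-T_j\to\rho$ weakly, and
$$\liminf\int w(f_j^2-T_j)^2dx\ge\int w\rho^2dx .$$
From the identity $f_j^4=(f_j^2-T_j)^2+2f_j^2T_j-T_j^2$ we conclude that
\begin{equation}\label{STEP}
\liminf_{j\to\infty}\int wf_j^4\,dx\ \ge\ \int w\Big(\rho^2+2\sum_{k\ne l}\rho_k\rho_l\Big)dx .
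\end{equation}

Cut $\R/\pi\Z$ into $n$ equal open arcs $I_k$ whose endpoints are not atoms of $\theta_*(\mu|_{S^*U})$, and let $\chi_k$ increase to the indicator function of $I_k$. Then the right side of \eqref{STEP} tends to
$$\int w\Big(3\rho^2-2\sum_k\mu_x(\theta\in I_k)^2\Big)dx .$$
The last sum is at most $\rho(x)\max_k\mu_x(\theta\in I_k)\le\rho(x)^2$. By Proposition \ref{NOATOM} it tends to zero almost everywhere as $n\to\infty$. Dominated convergence finishes the proof. \qed

\subsection{Completion of the proof of Theorem \ref{LAW}}
We may assume that $\int t^4d\nu<\infty$. Pass to a subsequence along which $\nu_j\to\nu$ and a semiclassical measure exists. We use a standard criterion: if nonnegative random variables converge in law, and their means converge to the finite mean of the limit, then they are uniformly integrable. In particular, full variance makes the $\phi_j^2$ uniformly integrable.

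For fixed $L$ we have $\int\min(t^4,L^4)\,d\nu_j\to\int\min(t^4,L^4)\,d\nu$. So if $L_j\to\infty$ slowly enough, the truncations
$$f_j=\max\big(-L_j,\min(\phi_j,L_j)\big)$$
satisfy $\int f_j^4dx\to\int t^4d\nu$. They converge in law to $\nu$, so the $f_j^4$ are uniformly integrable. Also
$$\|f_j-\phi_j\|^2_{L^2}\le\int_{|\phi_j|>L_j}\phi_j^2\,dx\to0 .$$
Thus $(f_j)$ is admissible. Applying Proposition \ref{LOWER} with $w$ increasing to $1$, we get
\begin{equation}\label{CHAIN}
\int t^4\,d\nu\ \ge\ 3\int\rho^2dx\ \ge\ 3\Big(\int\rho\,dx\Big)^2=3 .
\end{equation}
This proves Theorem \ref{LAW}. \qed

\subsection{Completion of the proof of Theorem \ref{MOMENT}}
Suppose that $\int\phi_j^4dx\to A<\infty$ along a subsequence. The laws $\nu_j$ are tight, so we may assume that $\nu_j\to\nu$ and that a semiclassical measure exists. The $\phi_j^2$ are uniformly integrable, so $\nu$ has full variance. By Fatou's lemma and \eqref{CHAIN}, $A\ge\int t^4d\nu\ge3$. This is the first assertion.

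If $A=3$, equality holds throughout \eqref{CHAIN}. Hence $\rho=1$, and $\phi_j^2\to1$ weakly in $L^2$. Moreover $\int\phi_j^4dx\to\int t^4d\nu$, so the $\phi_j^4$ are uniformly integrable and $(\phi_j)$ is itself admissible. By the Dunford--Pettis theorem, a further subsequence of $\phi_j^4$ converges weakly in $L^1$. The limit has integral $3$, and it is at least $3$ almost everywhere by Proposition \ref{LOWER}. So it equals $3$. Under \eqref{CONJ} this argument applies to every subsequence, which proves \eqref{LOCAL}. \qed

\section{Sine waves, spherical harmonics and Maass forms}\label{EX}

\subsection{Proof of Corollary \ref{NOSINE}}
If $F$ is a local weak limit, the law of $F(0)$ is a limit law. For \eqref{SINE} this law has second moment $1$ and fourth moment $3/2$, which Theorem \ref{LAW} forbids.

More generally, let $F$ be stationary, and suppose that almost surely $F(y)=\sum_\xi c_\xi e^{i\xi\cdot y}$ is a finite sum over distinct unit vectors, with $c_{-\xi}=\overline{c_\xi}$ and $\sum|c_\xi|^2=1$. By Lemma \ref{FOUR}, the spatial mean of $F^4$ is $3-3\sum|c_\xi|^4$, which is less than $3$. By the ergodic theorem, $F(0)$ has second moment $1$ and fourth moment less than $3$. Theorem \ref{LAW} again applies. \qed

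\subsection{Proof of Corollary \ref{SPHERE}}
The lower bound is Theorem \ref{MOMENT}. For the upper bound, choose $\phi$ uniformly from the unit sphere of the eigenspace, which has dimension $N=2\ell+1$. By the addition theorem, each value $\phi(x)$ is distributed as $\sqrt N$ times a coordinate of a uniform point of $S^{N-1}$. So the expectation of $\int\phi^4dx$ is $3N/(N+2)<3$. \qed

\subsection{Proof of Corollary \ref{ARITH}}
Pass to a torsion-free subgroup of finite index. This does not change value distributions, and the quotient satisfies \eqref{CURV}. In the dihedral case we choose the subgroup inside the kernel of the nebentypus, and multiply the forms by constants to make them real. The first assertion now follows from Theorem \ref{MOMENT}. The limit \eqref{CONJ} is proved in \cite{HK} for the stated dihedral forms, and in \cite{BK} for Hecke--Maass cusp forms of $SL(2,\Z)$ under the generalized Lindel\"of hypothesis. The second part of Theorem \ref{MOMENT} then gives \eqref{LOCAL}. \qed

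\section{Appendix}\label{APP}

We list the standard semiclassical facts used above; see \cite[Chapters 4, 5, 8 and 14]{Zw}. Their proofs are local, so $M$ need not be compact. Fix a locally finite family of real cutoffs $\kappa_i$, supported in charts, with $\sum\kappa_i^2=1$. For $a\in C_c^\infty(T^*M)$ define $\Op(a)=\sum_i\kappa_i\,a(x,hD)\,\kappa_i$, using left quantization in each chart.

\begin{itemize}
\item[(A1)] $\Op(a)$ is bounded on $L^p$ for $1\le p\le\infty$, uniformly in $h$. The function $\Op(a)f$ is supported in $\pi(\supp a)$, and its $C^k$ norms are bounded by powers of $h^{-1}$ times $\|f\|_{L^2}$. Also $\overline{\Op(a)f}=\Op(\overline{\check a})\overline f$.

\item[(A2)] If $\supp a$ misses $S^*M$, then $\Op(a)\phi_j=O(h^\infty)$ in $C^\infty$. If $a=1$ near the unit covectors over a compact set $E$, then $\phi_j-\Op(a)\phi_j\to0$ in $L^2(E)$.

\item[(A3)] Along a subsequence there is a finite $G^t$-invariant measure $\mu\ge0$ on $S^*M$, the semiclassical measure, such that for all $a,b\in C_c^\infty(T^*M)$ and $w\in C_c^\infty(M)$,
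$$\int w\,\Op(a)\phi_j\,\overline{\Op(b)\phi_j}\,dx\to\int w\,a\,\overline b\,d\mu,\qquad\int w\phi_j^2\,dx\to\int w\,d\mu .$$

\item[(A4)] The kernel of $\Op(a)$ is $O(h^\infty)$ away from the diagonal. Let $S$ be real, and let $S$ and $b$ range over bounded sets of $C^\infty$ and $C_c^\infty$ respectively. Then $e^{-iS/h}\Op(a)(e^{iS/h}b)$ is bounded in $C^\infty$. It is $O(h^\infty)$ where $(x,dS(x))$ stays a fixed positive distance from $\supp a$.

\item[(A5)] If $a$ is supported near $(x_0,\xi_0)$, then in a chart at $x_0$ the Fourier transform of $\Op(a)f$ is $O(h^N(1+|\zeta|)^{-N})\|f\|_{L^2}$, for every $N$, when $h\zeta$ lies outside a correspondingly small neighbourhood of $\xi_0$.
\end{itemize}

\end{document}
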